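\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Sph}{{\mathbb S}^{3}}
\newcommand{\R}{{\mathbb R}}

\begin{document}

\title{Linear flat embeddings of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A spatial embedding of a graph is called flat if every cycle bounds a disk whose interior misses the graph. We prove that every linklessly embeddable graph has a flat embedding in $\R^{3}$ all of whose edges are straight line segments. This proves a conjecture made by Sachs in 1983. It follows that intrinsic linkedness, intrinsic non-triviality and intrinsic non-freeness of a graph are all determined by its straight-line embeddings.
\end{abstract}

\maketitle

\section{Introduction}

All embeddings are piecewise linear, and we regard $\R^{3}$ as a subset of $\Sph$. Graphs are finite, and they are simple unless multiple edges are mentioned. Let $f$ be a spatial embedding of a graph $G$. A \emph{panel} for a cycle $Z$ of $G$ is a disk bounded by $f(Z)$ whose interior is disjoint from $f(G)$. We call $f$ \emph{flat} if every cycle has a panel. All knots and links in a flat embedding are trivial. We call $f$ \emph{linear} if it maps every edge onto a straight line segment in $\R^{3}$. An embedding of a planar graph is \emph{trivial} if its image lies on a $2$-sphere.

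A graph is \emph{intrinsically linked} if each of its spatial embeddings contains a non-splittable $2$-component link, and \emph{linklessly embeddable} otherwise. The first intrinsically linked graph, $K_{6}$, was found by Conway--Gordon \cite{CG} and Sachs \cite{Sachs}. Robertson--Seymour--Thomas \cite{RST} proved that the linklessly embeddable graphs are those with no minor in the Petersen family, and that they all have flat embeddings. Using this, Nikkuni \cite{Nikkuni} showed that a graph is intrinsically linked as soon as every embedding of it contains a non-trivial spatial subgraph of any kind.

Every planar graph can be drawn in the plane with straight edges \cite{Fary}. In 1983 Sachs \cite{Sachs} conjectured the spatial analogue: every linklessly embeddable graph has a linear embedding with no non-trivial link. Other intrinsic properties do change when only linear embeddings are allowed. Any given knot occurs in all linear embeddings of a large complete graph \cite{Negami}. Every linear embedding of $K_{9}$ contains a non-splittable $3$-component link, although some embedding of $K_{9}$ does not \cite{NP}. A proof of Sachs' conjecture was published by Stanfield \cite{Stanfield}, but Naimi \cite{Naimi} has given a counterexample to one of its steps, and we know of no repair. Our main result is the conjecture in its flat form. The proof is independent of \cite{Stanfield}.

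\begin{Theorem}\label{main}
Every linklessly embeddable graph has a linear flat embedding in $\R^{3}$.
\end{Theorem}

Thus straight edges force no non-trivial spatial subgraph that is not forced already. The first part of the next theorem extends \cite[Theorem 2.1]{Nikkuni} accordingly.

\begin{Theorem}\label{equiv}
{\rm (I)} For a graph $G$ the following are equivalent.
\begin{enumerate}
\item $G$ is intrinsically linked.
\item Every linear embedding of $G$ contains a non-splittable $2$-component link.
\item Every linear embedding of $G$ is non-trivial on some planar subgraph.
\item Every linear embedding of $G$ contains a spatial subgraph whose complement has a non-free fundamental group.
\end{enumerate}
{\rm (II)} Every flat embedding of a $4$-connected graph is ambient isotopic to a linear embedding.
\end{Theorem}

The assertion (II) is stated for all graphs in \cite{Stanfield}. We do not prove it in that generality.

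The difficulty lies in vertex splitting. After an edge has been contracted and the smaller graph has been straightened, the curve that prescribes how to split the vertex again may be too complicated to be realized by straight edges. We therefore straighten only the \emph{projection} by splitting vertices. The heights are then chosen all at once by Tutte's barycentric method \cite{Tutte}, and a linking number argument shows that they reproduce every crossing.

Several ingredients come from earlier work. The general position argument for barycentric drawings is due to Linial--Lov\'asz--Wigderson \cite{LLW}. The connectedness of the two sides of a hyperplane is central in \cite{HLS} and \cite{LS}. Alexa \cite{Alexa} extended Tutte's theorem to tetrahedral meshes with no $K_{6}$ or $K_{3,3,1}$ minor. Our comparison of crossings is in the spirit of the Wu invariant \cite{Taniyama}.

Section 2 collects facts on flat embeddings and deduces Theorem \ref{equiv} from Theorem \ref{main}. In Section 3 we find a suitable subdivision of $K_{4}$ in a $4$-connected graph. We straighten the projection in Section 4 and the heights in Section 5. Theorem \ref{main} is proved in Section 6.

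\section{Flat embeddings and proof of Theorem \ref{equiv}}

In this section graphs may have multiple edges. We use the following results from \cite{RST}; see also the summary \cite{RSTa}.
\begin{itemize}
\item[(F1)] A graph is linklessly embeddable if and only if it has a flat embedding. These graphs form a class closed under minors and $Y\Delta$-exchanges, and $K_{3,3,1}$ is not in this class. Deletion and contraction of edges preserve flatness of an embedding.
\item[(F2)] An embedding of a planar graph is flat if and only if it is trivial \cite{Wu}, and any two such embeddings are ambient isotopic \cite{Mason}.
\item[(F3)] An embedding is flat if and only if the complement of every spatial subgraph has a free fundamental group.
\item[(F4)] A flat embedding of a $4$-connected graph is unique up to ambient isotopy and mirror image.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{equiv}, assuming Theorem \ref{main}]
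The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are immediate, and $(3)\Rightarrow(4)$ follows from (F2) and (F3). If $G$ is not intrinsically linked, then the embedding given by Theorem \ref{main} violates (4), by (F3). Part (II) follows from Theorem \ref{main} and (F4), since the mirror image of a linear embedding is linear.
\end{proof}

We say that two cycles \emph{meet simply} if their intersection is empty or connected. The next lemma is a relative form of B\"ohme's lemma \cite{Bohme}, \cite[(2.1)]{RSTa}.

\begin{Lemma}\label{bohme}
In a flat embedding, let $\Delta_{1},\ldots,\Delta_{n}$ be panels with disjoint interiors for cycles $Z_{1},\ldots,Z_{n}$. If a further cycle $Z$ meets each $Z_{i}$ simply, then $Z$ has a panel whose interior misses every $\Delta_{i}$.
\end{Lemma}

\begin{proof}
Take a panel $\Delta$ for $Z$ in general position. Its interior meets $\Delta_{i}$ in circles, and in arcs with ends in $Z\cap Z_{i}$. An innermost circle or an outermost arc cuts off a disk $E$ from $\Delta_{i}$, bounded by this curve and possibly a subpath of $Z\cap Z_{i}$. Now $\partial E$ also bounds a disk in $\Delta$. Replacing that disk by a copy of $E$ pushed off $\Delta_{i}$ reduces the number of intersection curves.
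\end{proof}

\begin{Lemma}\label{sum}
Let $G=G_{1}\cup G_{2}$, where $X=G_{1}\cap G_{2}$ is an edge or a triangle. Let $f$ be an embedding of $G$ which is flat on $G_{1}$ and on $G_{2}$. Suppose that some $3$-ball $\Omega\supset f(G_{2})$ satisfies $\Omega\cap f(G_{1})=f(X)\subset\partial\Omega$. Then $f$ is flat.
\end{Lemma}

\begin{proof}
We may assume that $\partial\Omega\cap f(G)=f(X)$. If $X$ is an edge, put $\Delta=f(X)$. Otherwise let $\Delta$ be a disk in $\partial\Omega$ bounded by $f(X)$. In both cases $\partial\Omega\setminus\Delta$ is an open disk.

Consider cycles of $G_{i}$ which meet each other simply and meet $X$ in at most a vertex or an edge. By Lemma \ref{bohme} they have panels for $f|_{G_{i}}$ whose interiors miss each other and $\Delta$. These can be pushed through $\partial\Omega\setminus\Delta$ to the side of $\partial\Omega$ containing $G_{i}$, where they are panels for $f$. In particular, a cycle with at most one vertex in $X$ has a panel.

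Any other cycle $Z$ is divided by the vertices of $X$ into two or three paths. Close each path which is not an edge of $X$ by the edge of $X$ joining its ends, and take panels as above. Their union, together with $\Delta$ if there are three paths, is a disk bounded by $f(Z)$. Its interior meets $f(G)$ only in open edges of $X$, and we push it off these edges.
\end{proof}

A set of vertices is called \emph{connected} if it induces a connected subgraph.

\begin{Lemma}\label{curve}
Let $f$ be a flat embedding of $G$ and $e$ an edge. Let the vertices not on $e$ be divided into two connected sets $A_{1},A_{2}$, each adjacent to an end of $e$. Let $N$ be a regular neighborhood of $f(e)$, and $\gamma\subset\partial N$ the boundary of a disk in $N$ dual to $f(e)$. Let $E$ be a properly embedded disk in the exterior of $N$ which separates $A_{1}$ from $A_{2}$ and meets $f(G)$ only in edges between $A_{1}$ and $A_{2}$. Then $\gamma$ is isotopic in $\partial N\setminus f(G)$ to a curve meeting $\partial E$ in at most two points.
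\end{Lemma}

\begin{proof}
Delete the edges between $A_{1}$ and $A_{2}$, and all edges within $A_{i}$ outside a spanning tree. What remains in the exterior ball of $N$ is two trees $T_{1},T_{2}$, each reaching $\partial N$. Contracting the spanning trees gives a flat embedding of a planar graph on four vertices. By (F2) we may assume that it lies in a plane, with $A_{1}$ and $A_{2}$ on opposite sides of a line containing $e$. The perpendicular plane through this line gives a disk $E'$ in the exterior of $N$ which separates $T_{1}$ from $T_{2}$, and whose boundary meets $\gamma$ twice.

It remains to see that $\partial E$ and $\partial E'$ are isotopic in $\partial N\setminus f(G)$. Circles of $E\cap E'$ can be removed, since both trees reach $\partial N$. An outermost arc on $E'$ gives a half-disk which divides one side of $E$ into two balls. The tree on this side lies in one of them, so an isotopy across the other removes the arc. Once $E$ and $E'$ are disjoint, the region between them misses both trees.
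\end{proof}

\section{A frame in a $4$-connected graph}

Let $L$ be a set of vertices of $G$. A \emph{$k$-connector} for $L$ is a minimal connected subset of $V(G)\setminus L$ having at least $k$ neighbors in $L$. A $2$-connector is either a single vertex or an induced path joined to $L$ by exactly two edges, which go from its two ends to distinct vertices. The next lemma is a variant of well-known arguments on non-separating subgraphs; compare \cite{Tutte}, \cite{CM} and \cite[\S 3]{RSTh}.

\begin{Lemma}\label{connector}
Let $G$ be $(k+1)$-connected. Suppose that $U=V(G)\setminus L$ and $M_{0}\subset U$ are non-empty and connected, and that $U\setminus M_{0}$ contains a $k$-connector for $L$. Then it contains a $k$-connector $W$ such that $U\setminus W$ is connected.
\end{Lemma}

\begin{proof}
Choose a maximal connected set $M$ with $M_{0}\subset M\subset U$ such that $W=U\setminus M$ contains a $k$-connector. By maximality $W$ is connected. Call $v\in W$ \emph{essential} if $W\setminus\{v\}$ contains no $k$-connector. Every vertex of $W$ adjacent to $M$ is essential. It suffices to show that all vertices of $W$ are essential.

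Otherwise let $Z$ be a component of the set of inessential vertices. Let $v_{1},\ldots,v_{n}$ be its neighbors in $W$, and let $j$ be the number of its neighbors in $L$. Then $n\ge1$, and $n+j\ge k+1$ because $Z$ is not adjacent to $M$. Let $W_{i}$ be the component of $W\setminus\{v_{i}\}$ containing $Z$. Since $v_{i}$ is essential, some $t_{i}\in L$ is adjacent to $W$ but not to $W_{i}$. A shortest path in $W$ from $Z$ to a neighbor of $t_{i}$ passes through $v_{i}$, and hence through no other $v_{l}$. So $t_{i}$ is adjacent to $W_{l}$ for all $l\neq i$. Thus the $t_{i}$ are distinct, none is adjacent to $Z$, and $W_{1}$ has at least $j+n-1\ge k$ neighbors in $L$. This contradicts the essentiality of $v_{1}$.
\end{proof}

From here to the end of Section 5, $G$ is a $4$-connected, non-planar, linklessly embeddable graph, and $C$ is an induced cycle such that $K=V(G)\setminus V(C)$ is connected. Every vertex of $C$ has at least two neighbors in $K$.

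Let $Y$ be a $3$-connector for $V(C)$. If $|Y|\ge2$, then removing any non-cut vertex of $G[Y]$ leaves at most two neighbors on $C$. So each non-cut vertex is the only neighbor in $Y$ of some vertex of $C$, and there are two or three non-cut vertices. Hence one of the following holds.
\begin{itemize}
\item[(a)] $Y$ is a single vertex.
\item[(b)] $G[Y]$ is a subdivided claw, or a triangle with a possibly trivial path attached at each vertex. Exactly three edges join $Y$ to $C$, and they go from the three non-cut vertices to distinct vertices.
\item[(c)] $G[Y]$ is a path $y_{1}\cdots y_{n}$, $n\ge2$, with exactly three neighbors $b_{1},b_{2},b_{3}$ on $C$. The only neighbor of $b_{1}$ in $Y$ is $y_{1}$, and the only neighbor of $b_{2}$ is $y_{n}$.
\item[(d)] $G[Y]$ is a path $y_{1}\cdots y_{n}$, $n\ge2$. Exactly four edges join $Y$ to $C$, two at $y_{1}$ and two at $y_{n}$, and they go to distinct vertices.
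\end{itemize}
In particular, only the vertex $b_{3}$ in case (c) can have two neighbors in $Y$.

Call $W\subset K$ \emph{local} if its neighbors on $C$ lie in a subpath of $C$ with no inner vertex adjacent to $K\setminus W$. Call $W$ \emph{admissible} if $W$ and $K\setminus W$ are non-empty and connected, $W$ has at least three neighbors on $C$, and $W$ is not local.

\begin{Lemma}\label{admissible}
There is an admissible $3$-connector for $V(C)$.
\end{Lemma}

\begin{proof}
We first find an admissible set. Suppose that $C$ has length at least $4$. Since $G$ is $4$-connected and non-planar, the two paths theorem \cite[Theorem 1.3]{KTW} gives two disjoint paths, with interiors in $K$, whose ends alternate on $C$. Extend their interiors to a partition of $K$ into two connected sets. If one of these has three neighbors on $C$, it is admissible. Otherwise Lemma \ref{connector} gives a $2$-connector $M$, inside one of them, with $K\setminus M$ connected. The two neighbors of $M$ on $C$ are non-adjacent, and $K\setminus M$ is adjacent to all of $C$. So $K\setminus M$ is admissible.

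Suppose that $C$ is a triangle. We use the tripod theorem \cite[(3.5)]{RSTh}: a $3$-connected graph which cannot be drawn in a disk with three given vertices on the boundary contains a tripod on them. This means that there are disjoint paths $Q_{1},Q_{2},Q_{3}$ starting at these vertices, and two disjoint connected sets $M,W$ off the paths, each adjacent to all three last vertices $u_{1},u_{2},u_{3}$. Make the paths as short as possible. If one is non-trivial, then by $4$-connectivity there is a path from $M\cup W$, say from $M$, to a vertex $p\ne u_{i}$ of some $Q_{i}$, with interior disjoint from all these sets. Add its interior to $M$, and add the part of $Q_{i}$ after $p$ to $W$. This shortens $Q_{i}$. So all $Q_{i}$ are trivial, and extending $M,W$ to a partition of $K$ gives an admissible set.

Now let $W$ be a minimal admissible set and $M=K\setminus W$. We claim:
\begin{equation}\label{comp}
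\text{if $v\in W$ is adjacent to $M$, so is every component of $W\setminus\{v\}$.}
\end{equation}
Indeed, a component $Z$ not adjacent to $M$ has at least three neighbors on $C$, and $K\setminus Z$ is connected. By minimality $Z$ is local. Then $v$ and the two ends of the corresponding subpath of $C$ separate $Z$ from $M$, which is impossible.

By Lemma \ref{connector}, $W$ contains a $3$-connector $Y$ with $K\setminus Y$ connected. Suppose that $Y$ is local. An inner vertex of the corresponding subpath has at least two neighbors in $Y$. So we are in case (c), the subpath is $b_{1}b_{3}b_{2}$, and all neighbors of $b_{3}$ in $K$ lie in $Y$.

As $W$ is not local, $M$ has at least two neighbors on $C$. Let $Q$ be the subpath of $C$ through $b_{3}$ between two consecutive ones. Then $W$ has a neighbor $d$ on $C$ outside $Q$. Let $t\in W$ be adjacent to $d$. By (\ref{comp}), some $v\in W\setminus\{t\}$ is adjacent to $M$. Choose it so that the component of $W\setminus\{v\}$ containing $t$ is maximal. By (\ref{comp}) again, $W\setminus\{v\}$ is connected. It is adjacent to $d$, to $b_{3}$, and to $b_{1}$ or $b_{2}$, so it is admissible. This contradicts minimality. Hence $Y$ is admissible.
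\end{proof}

Fix an admissible $3$-connector $Y$. Put $B=K\setminus Y$ and $H=G-B$.

\begin{Proposition}\label{frame}
The graph $H$ is a subdivision of a wheel or of the triangular prism. It has a spanning subdivision $F$ of $K_{4}$, consisting of $C$ and three paths, the \emph{legs}, from a vertex $a\in Y$ to vertices $b_{1},b_{2},b_{3}$ of $C$, with the following properties.
\begin{enumerate}
\item The ends of a \emph{chord}, that is, an edge of $H$ not in $F$, lie on a common face of $F$ but not on a common branch path. Any two chords have a common end.
\item The neighbors of $B$ do not all lie on one face of $F$, and at least two of them lie on $C$.
\item If $q,w$ are consecutive on a leg, with $w$ nearer to $a$ and $w\neq a$, then all neighbors of $q$ in $Y$ are its neighbors on the leg.
\end{enumerate}
\end{Proposition}

\begin{proof}
In case (d), the neighbors of $y_{1}$ and of $y_{n}$ do not alternate on $C$. Otherwise $H$ would be a subdivision of $K_{3,3}$, all six branch vertices would be adjacent to $B$, and $G$ would have a $K_{3,3,1}$ minor. So $H$ is a subdivided wheel in cases (a) and (c) and in the claw case of (b), and a subdivided prism otherwise.

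Take for $a$ the vertex of $Y$ in case (a), the center of the claw or a vertex of the triangle in case (b), a neighbor of $b_{3}$ in case (c), and $y_{1}$ in case (d). Choose legs covering $Y$, one of which is the edge $ab_{3}$ in case (c). Then (1) and (3) hold by inspection.

The set $B$ is adjacent to $Y$, so its neighbors do not all lie on $C$. Suppose that its neighbors on $C$ lie in one of the three branch paths of $C$. Every vertex of $C$ off this path has two neighbors in $Y$. So we are in case (c), the only such vertex is $b_{3}$, and $Y$ is local. This contradiction proves (2).
\end{proof}

\begin{Lemma}\label{order}
There are connected sets $K=U_{0}\supset U_{1}\supset\cdots\supset U_{m}=\{a\}$ such that, with $L_{k}=V(G)\setminus U_{k}$, each difference $R=U_{k-1}\setminus U_{k}$ is of one of two types:
\begin{itemize}
\item[(E)] $R\subset B$ is a $2$-connector for $L_{k-1}$;
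\item[(L)] $R$ is a single vertex $w$ of a leg, and the next vertex $q$ of this leg, away from $a$, lies in $L_{k-1}$ and has no neighbor in $U_{k}$.
\end{itemize}
\end{Lemma}

\begin{proof}
At each stage $U\cap Y$ will be a union of initial parts of the legs. If $U\cap B$ contains a $2$-connector for $L$, apply Lemma \ref{connector} with $M_{0}=U\cap Y$ to make a step of type (E). This is possible at the first stage, by Proposition \ref{frame} (2).

Otherwise each component of $U\cap B$ has at most one neighbor in $L$. Since $B$ is connected and meets $L$, it has exactly one, which lies in $B$. The component therefore has at least three neighbors in $U\cap Y$. So if $U\neq\{a\}$, some leg meets $U\setminus\{a\}$. Let $w$ be its last vertex in $U$. Then $U\setminus\{w\}$ is connected. The next vertex $q$ has no neighbor in $U\cap B$, and by Proposition \ref{frame} (3) it has none in $(U\cap Y)\setminus\{w\}$.
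\end{proof}

\section{Straightening the projection}

We call $a,b_{1},b_{2},b_{3}$ the \emph{corners}. Fix any tetrahedron $\Omega\subset\R^{3}$, whose vertices we also name $a,b_{1},b_{2},b_{3}$, and any linear embedding of $C$ onto the boundary of the face $b_{1}b_{2}b_{3}$ which respects these names.

Choose linear coordinates in which the vertical projection $\pi\colon\R^{3}\to\R^{2}$ maps $b_{3}$ into the interior of the triangle $\pi(a)\pi(b_{1})\pi(b_{2})$. Then no face of $\Omega$ is vertical. For $p\in\Omega\setminus\{a\}$, let $\theta(p)$ be the angle at $\pi(a)$ from $\pi(b_{1})$ to $\pi(p)$. By a generic choice of coordinates, the vertices of $C$ have distinct angles.

Let $G_{k}$ be the simple graph obtained by contracting $U_{k}$ to the vertex $a$, so that $G_{m}=G$. It contains a contracted copy of $F$. An embedding of $G_{k}$, possibly with some edges doubled, is \emph{framed} if it is flat, lies in $\Omega$, extends the given embedding of $C$, maps $F$ onto the $1$-skeleton of $\Omega$, and maps everything else into the interior. Two framed embeddings are \emph{equivalent} if a homeomorphism of $\Omega$ carries one to the other. A framed embedding $f$ is \emph{straight} if $\pi\circ f$ is linear and injective on every edge.

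\begin{Proposition}\label{proj}
There is a straight framed embedding $f$ of $G$ such that, in the drawing $\pi\circ f$, every vertex of $B$ lies in the interior of the convex hull of its neighbors.
\end{Proposition}

\begin{proof}
\emph{Step 1: the embeddings $f_{k}$.} Take a flat embedding of $G$. The faces of $H$ meet each other simply, so by Lemma \ref{bohme} they have panels whose union is a sphere. The connected set $B$ lies, with its edges, in one of the complementary balls. Identify this ball suitably with $\Omega$ and push the chords into its interior. This gives a framed embedding $f_{m}$ of $G$.

Given $f_{k}$, contract $R=U_{k-1}\setminus U_{k}$ to a vertex $w$ and keep only one edge $e$ from $w$ to $a$. Call the result $f'_{k}$. In type (L), $e$ is an edge of a leg. Now contract $e$. For every common neighbor of $a$ and $w$ this creates a double edge, and we delete one of its two edges, never an edge of $F$. This defines a framed embedding $f_{k-1}$.

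We shall use the following remark on framed embeddings.
\begin{itemize}
\item[($*$)] Suppose that some cycles meet each other simply, and each meets three of the four faces of $F$ simply. Then they have panels in $\Omega$ with disjoint interiors.
\end{itemize}
To see this, treat the cycles in turn. Lemma \ref{bohme} gives a panel avoiding the earlier ones and three faces of $\Omega$. The exterior of $\Omega$ contains no edge, so it can be pushed into $\Omega$ through the fourth face, keeping the graph fixed.

We prove by induction on $k$ that $f_{k}$ is equivalent to a straight embedding $g_{k}$ with the following properties.
\begin{itemize}
\item[(i)] For any number which is not the angle of a vertex, the vertices of $L_{k}$ with smaller angle form a connected set, and so do those with larger angle.
\item[(ii)] The neighbors of $a$ in $G_{k}$ have distinct angles.
\item[(iii)] In the projection, every vertex of $B\cap L_{k}$ lies in the interior of the convex hull of its neighbors.
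\end{itemize}
The case $k=m$ is the proposition.

\emph{Step 2: the case $k=0$.} The graph $G_{0}$ is a wheel with rim $C$. Consider a branch path of $C$ with at least one inner vertex. By ($*$), the triangles formed by $a$ and its edges have panels in $\Omega$. Their union is a disk with the same boundary as the corresponding face of $\Omega$. The ball between the disk and the face meets no other spoke. So the spokes ending on this branch path can be moved next to the face, over straight segments. Doing this for the three branch paths gives $g_{0}$, which clearly satisfies (i)--(iii).

\emph{Step 3: the splitting curve.} Suppose that $g_{k-1}$ is given. Let $z$ be a common neighbor of $a$ and $w$ in $f'_{k}$. By Lemma \ref{order}, there are three possibilities: $z\in B$; $z$ is a vertex of $C$ other than a corner; or one of the two edges from $a$ to $z$ in $f'_{k}/e$ belongs to a leg. In each case ($*$) applies to the cycle formed by the two edges. Thus $f'_{k}/e$ is equivalent to an embedding $g$ obtained from $g_{k-1}$ by adding close parallel copies of some edges at $a$.

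We put each copy directly above or below its edge. For an edge of the leg to $b_{1}$ or $b_{2}$ there is no room for this, and we push the copy slightly into $\Omega$ instead. No other edge comes near the interior of such an edge, so the copy can be slid freely towards it, and we treat both as having the same angle.

Cut off the corner $a$ of $\Omega$ by a nearby vertical plane, and let $\Lambda$ be the triangular section. Let $\rho$ be an affine function which vanishes at $a$ and equals $1$ on $\Lambda$. Let $N$ be a regular neighborhood of $a$ such that $N\cap\Omega$ is the cone over $\Lambda$. The edges at $a$ meet $\Lambda$ in marked points, three of which are the vertices of $\Lambda$. Color a marked point blue if its edge comes from $w$, and red otherwise.

In $f'_{k}$, the ball $N$ corresponds to a regular neighborhood of $e$. Let $\gamma\subset\partial N$ be the boundary of its dual disk, and let $\beta$ be the part of $\Lambda$ on the blue side of $\gamma$. In type (E), $\beta$ is a disk in the interior of $\Lambda$. In type (L), exactly one vertex of $\Lambda$ is blue, and $\beta$ is a disk meeting $\partial\Lambda$ in an arc through this vertex. Up to equivalence, $f'_{k}$ is recovered from $g$ and $\beta$ as follows:
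\begin{itemize}
\item[($**$)] Choose $d\in\beta$, the blue vertex in type (L) and an interior point in type (E). Put $w$ on the segment $ad$. Join $w$ to the blue points by disjoint arcs in the cone over $\beta$ along which $\rho$ increases. Leave the red edges as they are.
\end{itemize}

By (ii), we can choose disjoint vertical segments $\ell_{1},\ell_{2},\ldots$ across $\Lambda$, each of constant angle, with one between the angles of any two consecutive neighbors of $a$. We choose their angles different from those of all vertices. Complete them, by disjoint arcs in $\partial N\setminus\Lambda$, to closed curves $\hat\ell_{j}$. By (i), the vertical plane through $a$ and $\ell_{j}$ gives a disk $E$ as in Lemma \ref{curve} for the flat embedding $f'_{k}$. So for each $j$, the curve $\gamma$ is isotopic to one meeting $\hat\ell_{j}$ at most twice.

We can achieve this for all $j$ at once by removing innermost bigons, free of marked points, between $\gamma$ and the $\hat\ell_{j}$. An arc of $\partial\Lambda$ in such a bigon cannot have both ends on $\hat\ell_{j}$, because each component of $\partial\Lambda\setminus\hat\ell_{j}$ contains a marked point. It cannot have both ends on $\gamma$, because $\gamma$ crosses each side of $\Lambda$ at most once. Hence the isotopies can be chosen to preserve $\Lambda$. Afterwards $\beta\cap\ell_{j}$ is empty, or an arc, or two arcs which both meet $\partial\Lambda$.

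\emph{Step 4: splitting with a straight projection.} In type (E), $w$ has at least two neighbors in $L_{k-1}$, and we choose $d$ on a segment $\ell_{j}$ with blue points on both sides. In either type, join $d$ to the other blue points by arcs in $\beta$, disjoint except at $d$. As $\beta$ is a disk, we may assume that each arc meets each component of each $\beta\cap\ell_{j}$ at most once.

We claim that each arc meets each $\ell_{j}$ at most once. Otherwise $\beta\cap\ell_{j}$ has two components, and one of them separates $d$ from the other in $\beta$. We are then in type (L), and both components meet $\beta\cap\partial\Lambda$. This set consists of two segments from $d$ on which $\theta$ is monotone. So each component can be reached from $d$ without meeting the other, a contradiction.

Each region into which the $\ell_{j}$ cut $\Lambda$ contains the one or two marked points of a single neighbor $z$. Apply a homeomorphism of the region, fixing its boundary and preserving its set of marked points, which makes $\theta$ strictly monotone on our arcs. If the region has at most one marked point in its interior, this is an isotopy. Otherwise it twists the two parallel edges to $z$ around each other, and the twist can be undone at $z$. So we may assume that $\theta$ is strictly monotone on the arc $\alpha_{z}$ from $d$ to the blue point of $z$, for every $z$.

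Put $w$ on the segment $ad$, very close to $a$. Along the segment from $\pi(w)$ to $\pi(z)$, the function $\rho$ increases and $\theta$ moves monotonically from $\theta(d)$ to $\theta(z)$. In $N$, lift this segment to the cone over $\alpha_{z}$. Outside $N$, lift it to a small perturbation of the old edge. The blue edge of a leg is simply kept. By ($**$), the resulting straight embedding is equivalent to $f'_{k}$.

It satisfies (i)--(iii). In type (E), $w$ has a new angle and has neighbors of both smaller and larger angle. Being close to $a$, it lies in the projection inside the triangle spanned by $a$ and two such neighbors. In type (L), $w$ has the same angle as its neighbor $q$, and $q$ is no longer adjacent to $a$. Condition (iii) persists for the old vertices because $w$ is close to $a$.

\emph{Step 5: restoring a path.} It remains to treat type (E) when $R$ is a path $w_{1}\cdots w_{n}$ with $n\ge2$. Then $w$ has exactly three neighbors $a,z,z'$, and every $w_{i}$ is adjacent to $a$ in $G_{k}$. By ($*$), the triangles $aw_{i}w_{i+1}$ have panels in $\Omega$, and these form a disk. So $f_{k}$ arises from $f'_{k}$ by widening the edge $aw$ into a thin fan whose base lies along the path $zwz'$. Any twisting of the fan can be undone at $a$. We may therefore draw $R$, in the projection, as a short strictly convex polygonal arc which rounds off the corner of $zwz'$ at $w$. The resulting embedding $g_{k}$ is straight and satisfies (i)--(iii).
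\end{proof}

\section{Straightening the heights}

Write $f=(D,h)$ for the embedding in Proposition \ref{proj}, where $D=\pi\circ f$ and $h$ is the height. A \emph{weight system} $\lambda$ assigns to each non-corner vertex $v$ numbers $\lambda_{vz}\ge0$ with sum $1$, where $z$ runs over the neighbors of $v$. Suppose that from every vertex some corner can be reached along arcs of positive weight. Then the equations
\begin{equation}\label{harm}
u(v)=\sum_{z}\lambda_{vz}u(z),
\end{equation}
with the corners placed at the vertices of $\Omega$, have a unique solution in $\R^{3}$. It depends rationally on $\lambda$. We extend it linearly over the edges.

By Proposition \ref{proj} there is a weight system $\lambda^{0}$ for which $D$ satisfies (\ref{harm}), such that all weights at a vertex of $B$ are positive, and a non-corner vertex of $F$ has positive weights exactly on its two neighbors in $F$. Its solution has the form $u_{0}=(D,h_{0})$, and it agrees with $f$ on $F$. The map $u_{0}$ need not be an embedding.

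\begin{Lemma}\label{limit}
We have $u_{0}(G)\subset\Omega$ and $u_{0}^{-1}(\partial\Omega)=H$, and $u_{0}$ is injective on $H$. If $T$ is a triangle and $e$ is an edge disjoint from $T$, then $u_{0}(e)$ does not meet the convex hull of $u_{0}(T)$ in $\partial\Omega$.
\end{Lemma}

\begin{proof}
By Proposition \ref{frame} (2) and the connectedness of $B$, all four barycentric coordinates are positive on $B$. By Proposition \ref{frame} (1), the chords lie in faces of $\Omega$ without crossing. This proves the first sentence. If $T$ has a vertex in $B$, its convex hull meets $\partial\Omega$ in at most a vertex or an edge of $T$. Otherwise $T$ is a face of $H$, and its convex hull is the corresponding region of $\partial\Omega$.
\end{proof}

Any four vertices of $G$ can be joined to the corners by disjoint paths. Put weight $1$ on the arcs of these paths, and direct all other vertices towards them. The solution then places the four vertices at the four corners. So the determinant measuring their affine independence is a non-zero rational function of $\lambda$ (this is the argument of \cite{LLW}). The same holds for the projections of any three vertices.

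Hence there are weight systems $\lambda$ arbitrarily close to $\lambda^{0}$, with all weights positive, whose solution $u=(D',h')$ has no four vertices coplanar and no three vertices collinear in $D'$. In the rest of this section $\lambda$ is such a system, sufficiently close to $\lambda^{0}$. Then $f'=(D',h)$ is a small perturbation of $f$, so it is a flat embedding. The only double points of $D'$ are crossings of disjoint edges.

For an affine function $\varphi$ on $\R^{3}$, let $G_{+}$ and $G_{-}$ be the sets of points of $G$ where $\varphi\circ u$ is positive and negative. Call $\varphi$ \emph{good} if both sets are connected and contain corners, and any two corners in $G_{\pm}$ are joined in $F\cap G_{\pm}$.

\begin{Lemma}\label{good}
Let $Q$ be a compact subset of the interior of $\Omega$. If $\lambda$ is close enough to $\lambda^{0}$, then every non-constant affine function with a zero in $Q$ is good.
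\end{Lemma}

\begin{proof}
By the maximum principle, every component of $G_{+}$ contains a corner. Normalize $\varphi$ so that $\max_{\Omega}|\varphi|=1$. Some corner $b$ has $\varphi(b)\ge c$, where $c>0$ depends only on $Q$. Let $b'$ be another corner in $G_{+}$. At the inner vertices of the branch path from $b'$ to $b$, the function $\varphi\circ u_{0}$ is bounded below by a positive constant independent of $\varphi$. So this path lies in $G_{+}$ when $\lambda$ is close to $\lambda^{0}$. The same argument applies to $G_{-}$.
\end{proof}

\begin{Proposition}\label{heights}
At every crossing of $D'$, the same edge is on top in $u$ and in $f'$. Consequently $(D',(1-t)h+th')$ is an embedding for all $t\in[0,1]$, and $u$ is a linear flat embedding.
\end{Proposition}

\begin{proof}
As $\lambda\to\lambda^{0}$, the crossings of $D'$ accumulate only at pairs $(x,y)$ of points on disjoint edges with $D(x)=D(y)$. For such a pair, the midpoint of $u_{0}(x)$ and $u_{0}(y)$ is interior to $\Omega$. This follows from Lemma \ref{limit}, since no face is vertical. So the midpoints of all crossings of $u$ lie in the interior of a fixed compact set $Q$ as in Lemma \ref{good}.

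If $x\in F$, then $f(x)=u_{0}(x)$ is an end of a vertical chord of $\Omega$, and $f(y)$ and $u_{0}(y)$ are other points of this chord. So the assertion holds at all crossings involving $F$.

For $1$-chains $c,c'$ of $G$, or of a subdivision, let $S(c,c')$ be the signed number of crossings where $c$ passes over $c'$ in $f'$, minus the corresponding number for $u$. The form $S$ is bilinear. It vanishes if either chain lies in $F$, or if the two chains have disjoint projections. Moreover,
\begin{equation}\label{vanish}
S(c,c')=0\quad\text{if $\varphi$ is good, $c\subset G_{+}$, $c'\subset G_{-}$, and $\partial c,\partial c'$ lie on corners.}
\end{equation}
Indeed, close up $c$ in $F\cap G_{+}$ and $c'$ in $F\cap G_{-}$. This does not change $S$, which now becomes a difference of two linking numbers. The one for $f'$ is zero by flatness. The one for $u$ is zero because the cycles are separated by a plane.

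Let $(x_{0},y_{0})$ be a crossing, and let $I\ni x_{0}$ and $J\ni y_{0}$ be short subarcs of the two edges. We must show that $S(I,J)=0$. Choose a continuous function $\kappa\ge0$ on the square $\Sigma=I\times J$ which vanishes exactly on $\partial\Sigma$. For $p=(x,y)\in\Sigma$, let $\varphi_{p}$ be the affine function which vanishes at the midpoint of $u(x)$ and $u(y)$ and has gradient
\[
\bigl(D'(x)-D'(y),\ \kappa(p)(h'(x)-h'(y))\bigr).
\]
Since $h'(x_{0})\ne h'(y_{0})$, we have $\varphi_{p}(u(x))>0>\varphi_{p}(u(y))$ for all $p$. Each $\varphi_{p}$ is good. For $p\in\partial\Sigma$ its zero set is a vertical plane.

For each $p=(x,y)$ there are paths from corners to $x$ in $G_{+}$ and to $y$ in $G_{-}$. After their ends are moved along $I$ and $J$, they also serve for all nearby $p$. By compactness there is a fine triangulation of $\Sigma$, with paths $s_{i}$ and $t_{i}$ from corners to $x_{i}$ and $y_{i}$ for each vertex $i=(x_{i},y_{i})$, having the following property. For every simplex $\sigma$ and every $p\in\sigma$, the paths $s_{i}$ $(i\in\sigma)$ and the projection of $\sigma$ to $I$ lie on the positive side of $\varphi_{p}$, while the paths $t_{i}$ and the projection of $\sigma$ to $J$ lie on the negative side. We choose the $x_{i}$ and $y_{i}$ away from crossings, and subdivide $G$ at them.

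Let $\xi_{i}$ be the subarc of $I$ from its initial point to $x_{i}$, and define $\eta_{i}\subset J$ likewise. Regard $s,t,\xi,\eta$ as $0$-cochains on $\Sigma$ whose values are $1$-chains of $G$. Write $\langle\ ,\ \rangle$ for the cup product of such cochains with respect to the pairing $S$. On each triangle, the values of $\delta(s-\xi)$ and $\delta(t-\eta)$ are chains as in (\ref{vanish}). Hence $\langle\delta(s-\xi),\delta(t-\eta)\rangle=0$. Expanding this and using Stokes' formula, we obtain
\[
\langle\xi,\delta\eta\rangle[\partial\Sigma]
=\bigl(\langle s,\delta\eta\rangle-\langle\delta\xi,t\rangle-\langle s,\delta t\rangle\bigr)[\partial\Sigma].
\]
The left side is $\pm S(I,J)$. Every term on the right pairs two chains separated by a vertical plane, and so is zero. Thus $S(I,J)=0$.
\end{proof}

A triangle in a linear embedding is \emph{empty} if its convex hull meets no vertex or edge disjoint from the triangle. Emptiness survives small perturbations.

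\begin{Lemma}\label{empty}
Every triangle of $G$ is empty in $u$.
\end{Lemma}

\begin{proof}
Suppose that an edge $e$ pierces the convex hull of a triangle $T$. By Lemma \ref{limit}, when $\lambda$ is close to $\lambda^{0}$ the piercing point lies in a fixed compact subset of the interior of $\Omega$. For the same reason $T\not\subset H$, and no edge of $F$ pierces $T$. By Lemma \ref{good}, the plane of $T$ is the zero set of a good function.

As $T$ has at most two vertices in $F$, some path in $F-V(T)$ joins a corner in $G_{+}$ to a corner in $G_{-}$. It contains an edge $e'$ crossing the plane. Join $e$ and $e'$ by a path in $G_{+}$ and a path in $G_{-}$. The resulting cycle has linking number $\pm1$ with $T$, which contradicts flatness.
\end{proof}

\section{Proof of Theorem \ref{main}}

Call a linklessly embeddable graph \emph{basic} if it is $4$-connected, or complete with at most four vertices.

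\begin{Lemma}\label{decomp}
Every linklessly embeddable graph $G$ is a subgraph of a graph which has a tree-decomposition into basic graphs, with adjacent pieces meeting in complete graphs on at most three vertices.
\end{Lemma}

\begin{proof}
We use induction on the number of vertices. We may assume that $G$ has at least five vertices and is not $4$-connected. Let $X$ be a minimum separator. Then $|X|\le3$, and every component of $G-X$ is adjacent to all of $X$. Split $G$ along $X$ into two smaller graphs, and make $X$ complete in both. Each of them is obtained from a minor of $G$ by at most one $Y\Delta$-exchange, so it is linklessly embeddable by (F1). Decompose both graphs, and join two pieces containing $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to embed the graph given by Lemma \ref{decomp}. Delete from the decomposition tree the edges whose intersections have at most two vertices, and call the resulting subtrees \emph{clusters}. Order the pieces so that each is adjacent in the tree to an earlier one, and each cluster is listed consecutively. We add the pieces in this order. We maintain a linear flat embedding $\Gamma$, in general position, of the union of the pieces added so far, in which all triangles of the pieces of the current cluster are empty.

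Let $G'$ be the next piece, and $X$ its intersection with the earlier ones. If $G'$ is a single vertex there is nothing to do. If $X$ has fewer than two vertices, choose an edge of $G'$ containing $X$ and add it to $\Gamma$ as a short pendant or isolated segment. So we may assume that $X$ is an edge or a triangle, and that $G'\neq X$.

We choose a tetrahedron $\Omega$ with $\Omega\cap\Gamma=X$ as follows.

If $X$ is an edge, a new cluster begins. By general position, the line containing $X$ meets $\Gamma$ only in $X$. As one edge of $\Omega$ we may take any segment of this line containing $X$. We put the other two vertices very near the midpoint of $X$, close to a generic half-plane bounded by the line.

If $X$ is a triangle, it belongs to the current cluster and is empty. Two empty triangles in general position meet only in a common face. We take the convex hull of $X$ and a point very near its barycenter. Then $\Omega$ meets the convex hull of every other triangle $T$ of the current cluster only in $T\cap X$.

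\emph{Case 1: $G'$ is planar.} Every triangle of $G'$ is non-separating, so it bounds a face. Triangulate $G'$, and choose as the outer face a triangle containing $X$. Take $\Omega$ so that the vertices of $X$ are vertices of $\Omega$. By \cite{Fary}, draw the triangulation with straight edges in a face of $\Omega$, with $X$ in its given position. Lift the inner vertices slightly into $\Omega$. This gives a trivial linear embedding of $G'$ in which all triangles are empty. Its union with $\Gamma$ is flat by Lemma \ref{sum}.

\emph{Case 2: $G'$ is non-planar, and hence $4$-connected.} There is an induced non-separating cycle $C\supset X$. If $X$ is a triangle we take $C=X$, and if $X$ is an edge we use Tutte's theorem that every edge of a $3$-connected graph lies in such a cycle \cite{Tutte}. Apply Proposition \ref{frame} to $G'$ and $C$. If $X$ is an edge, it lies in a branch path of $C$. So in both cases we can choose $\Omega$ as above, together with an embedding of $C$ onto the boundary of a face which agrees with $\Gamma$ on $X$.

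Let $f=(D,h)$, $u_{0}=(D,h_{0})$ and $u=(D',h')$ be the maps of Sections 4 and 5 for these data. By Lemma \ref{sum}, $\Gamma\cup f(G')$ is flat. Move $f$ linearly to $(D',h)$, and then move the heights linearly to $h'$. By Proposition \ref{heights}, this is an isotopy of $G'$. If the vertices of $X$ move, which they do only slightly, let the edges of $\Gamma$ follow them.

We check that this isotopy creates no intersection with the rest of $\Gamma$. All of its maps are small perturbations, on a fixed subdivision of $G'$, of the maps
\[
(D,(1-t)h+th_{0}),\qquad 0\le t\le1.
\]
These form a compact family of maps into $\Omega$. They collapse no segment, and only points of $X$ are mapped into $X$. An edge of $\Gamma$ outside $X$ meets $\Omega$ in at most an endpoint, where its direction lies outside the tangent cone of $\Omega$. So no new intersection occurs when $\lambda$ is close enough to $\lambda^{0}$. Therefore the union of $\Gamma$ and $u(G')$ is a linear flat embedding. The triangles of $G'$ are not pierced by edges of $G'$, by Lemma \ref{empty}.

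In both cases it remains to check emptiness across $X$. The new triangles lie in $\Omega$, and $\Gamma$ meets $\Omega$ only in $X$. The new edges lie in $\Omega$, and the old triangles of the current cluster meet $\Omega$ only in faces of the convex hull of $X$. In Case 1 this shows directly that all these triangles are empty. In Case 2, together with Lemma \ref{limit}, it shows that no old edge meets a disjoint new triangle, and no new edge meets a disjoint old triangle other than $X$, for the limit map $u_{0}$. The same then holds for $u$.

A further small perturbation restores general position. This completes the induction and the proof.
\end{proof}

\end{document}
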